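\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.5cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{BC}{Base case}
\newtheorem*{ClaimA}{Claim 1}
\newtheorem*{ClaimB}{Claim 2}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\X}{\mathsf X}
\newcommand{\Y}{\mathsf Y}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{The Erd\H{o}s--Moser problem on restricted sumsets for sets of polynomial height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $A$ be a set of $n$ integers, and let $\phi(A)$ be the largest size of a set $B\subseteq A$ whose restricted sumset $2^{\wedge}B$ is disjoint from $A$. Erd\H{o}s and Moser asked in 1965 how small $\phi(A)$ can be. The known bounds are $(\log n)^{1+c}$ from below and $\exp(O(\sqrt{\log n}))$ from above. We prove that, for every fixed $C>1$, the minimum over sets $A\subseteq[-n^C,n^C]$ is $\exp((\log n)^{1/2+o(1)})$.
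\end{abstract}

\section{Introduction}
For a set $B$ of real numbers write $2^{\wedge}B=\{b+b': b,b'\in B,\ b\ne b'\}$. One basic question about a restricted sumset is how small it can be. Wang and Tang \cite{WT} recently completed the proof of the Freiman--Lev conjecture on this question.

\begin{thmA}
If $A\subseteq[0,l]$ consists of $k>7$ integers, $0,l\in A$ and $\gcd(A)=1$, then $|2^{\wedge}A|\ge\min(l+k-2,\,3k-7)$.
\end{thmA}

An older question, which has also been approached through Freiman's theory, is where a restricted sumset can lie. Put
$$\phi(A)=\max\{|B|: B\subseteq A,\ 2^{\wedge}B\cap A=\emptyset\}.$$
Erd\H{o}s and Moser \cite{Er} asked for the least value of $\phi(A)$ when $|A|=n$. In 1971, Choi \cite{Ch} showed that it lies between $\log_2n$ and $n^{2/5+o(1)}$. In 2005, Ruzsa \cite{Ru} obtained the best known upper bound.

\begin{thmB}
There are sets $A$ of $n$ positive integers with $\phi(A)\le\exp(O(\sqrt{\log n}))$.
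\end{thmB}

In the same year, Sudakov, Szemer\'edi and Vu \cite{SSV} gave the first superlogarithmic lower bound. The best one in the literature is due to Sanders \cite{Sa}. Beker \cite{Be} found another proof, valid for every $c<1/68$.

\begin{thmC}
There is $c>0$ such that $\phi(A)\ge(\log n)^{1+c}$ for every set $A$ of $n$ integers, if $n$ is large.
\end{thmC}

We show that the exponent $1/2$ of Theorem B cannot be lowered unless the elements of $A$ are enormous compared with $n$.

\begin{thm}\label{T1}
Let $\varepsilon,C>0$ and let $n$ be sufficiently large. If a set $A$ of $n$ positive reals meets at most $(\log n)^C$ of the intervals $[2^j,2^{j+1})$, $j\in\Z$, then
$$\phi(A)\ge\exp\big((\log n)^{1/2-\varepsilon}\big).$$
\end{thm}

Ruzsa's sets meet many more dyadic intervals than this, so sharpness needs a new construction.

\begin{thm}\label{T2}
For every large $n$ there is a set $A$ of $n$ positive integers, each at most $ne^{O(\sqrt{\log n})}$, with
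$\phi(A)\le\exp\big(O(\sqrt{\log n}\,(\log\log n)^2)\big)$.
\end{thm}

Applying Theorem \ref{T1} to the elements of the more frequent sign, we obtain the following result.

\begin{cor}
Let $C>1$ be fixed and $n^C\le M\le\exp((\log n)^C)$. The minimum of $\phi(A)$ over sets of $n$ integers in $[-M,M]$ is $\exp((\log n)^{1/2+o(1)})$.
\end{cor}

We have not been able to remove the hypothesis on dyadic intervals. Thus the exponent for sets of unrestricted height is not determined here.

Throughout, a \emph{$k$-chain} is a sequence of sets $X_0,X_1,\ldots$ such that any $k$ elements of $X_j$ include two distinct ones whose midpoint lies in $X_{j+1}$. If $\phi(A)<k$, the rescaled dyadic blocks of $A$ form a $k$-chain. A single step of a chain may shrink the set by a factor of about $k$. We show that these losses cannot accumulate, by carrying along the chain a measure that is not concentrated on any Bohr set.

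Section \ref{S2} collects lemmas on Bohr sets.

In Section \ref{S3} we use a few steps of the chain to make a sparse measure locally dense. The entropy minimization there adapts an argument of Raghavan \cite{Ra}, which builds on Gowers, Green, Manners and Tao \cite{GGMT}. We need a version relative to a Bohr set, with no loss depending on its rank.

In Section \ref{S4} we prove a container statement for spread measures. Our notion of spreadness is a relative of that of Kelley and Meka \cite{KM}.

In Section \ref{S5} we combine these results with a potential of Erd\H{o}s--Selfridge type \cite{ES}. This multiplies the number of steps that we control at very little cost.

In Section \ref{S6} we prove Theorem \ref{T2}. Layers are stacked as in \cite{Ru}, but are cut out by congruences. These come from a variant of Trevisan's extractor \cite{Tr}, which uses the Nisan--Wigderson generator \cite{NW}, with the weak designs of \cite{RRV}.

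Section \ref{S7} completes the proof of Theorem \ref{T1} by induction.

\section{Lemmas}\label{S2}
In Sections \ref{S2}--\ref{S5}, $0<\varepsilon<1/4$ is fixed, $P$ is a large prime and $G=\Z/P\Z$. Put
$$q=\lceil\log P\rceil,\quad \ell=\log q,\quad k=\lceil\exp(q^{1/2-\varepsilon})\rceil,\quad \kappa=\ell^4\log k,\quad m=\lceil2\ell^3\rceil,$$
$$L=\lceil q^{\varepsilon/30}\rceil,\quad \eta=L^{-3},\quad w=L^3\kappa^2,\quad R=2^mq^{23m}.$$
We fix a $k$-chain $(X_j)$ in $G$. A \emph{measure} is a probability mass function. We write $\mu(F)=\sum\mu(x)F(x)$ and $\hat\mu(\theta)=\sum\mu(x)e^{-2\pi i\theta x/P}$, and $\|x\|$ is the distance from $x/P$ to $\Z$.

A \emph{gauge} is an expression $N(t)=\sum_{\theta\in G}M_\theta\|\theta t\|$ with integers $M_\theta\ge0$. Its \emph{rank} is the number of nonzero $M_\theta$. Its \emph{size} and \emph{span} are
$$|N|=\sum_{M_\theta>0}\log_2(2M_\theta),\qquad S(N)=\Big\{\sum c_\theta\theta: c_\theta\in\Z,\ |c_\theta|\le M_\theta\Big\}.$$
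Size is subadditive, and $S(N+N')=S(N)+S(N')$. We write $N\le N'$ for pointwise and $N\preceq N'$ for coefficientwise inequality.

A positive function $F$ is \emph{$N$-regular} if $F(x+t)\le e^{N(t)}F(x)$ for all $x,t$. This property is preserved by sums, maxima, minima and convolution with a measure. Let $K_N$ be the measure proportional to $e^{-N}$, and let $K_{N,a}=K_N(\cdot-a)$. Both are $N$-regular.

A set is \emph{$S$-separated} if no difference of two distinct elements lies in $S$. It is \emph{$S$-dissociated} if no nontrivial combination with coefficients $0,\pm1$ lies in $S$.

\begin{lem}\label{L1}
Let $N'\ge q^2N$ and $K=K_{N'}$.

(1) $K(e^N)\le e^{1/q}$ and $K(e^N1_{N>1/2})\le1/P$. Hence $F/2\le F*K\le2F$ for $N$-regular $F$.

(2) $\hat K\ge0$ everywhere, and $\hat K\ge1/2$ on $S(N)$.

(3) Every $N$-regular measure is at most $e^{2|N|}/P$.
\end{lem}

\begin{proof}
We have $K(e^{N'})\le P$, and (1) follows by the inequalities of Jensen and Markov. The nonconstant Fourier coefficients of the distance to the nearest integer are nonpositive, so $\hat K\ge0$. For $\theta\in S(N)$ we have $\|\theta t\|\le N(t)$, and $K(N)\le1/q$. This gives (2). By pigeonhole, at least $2^{-|N|}P$ elements $t$ have $N(t)\le|N|$. This gives (3).
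\end{proof}

\begin{lem}\label{L2}
Let $N,N_1,N_2$ have rank at most $q^2$.

(1) If $\|\theta t\|\le1/6$ for all $\theta\in S(q^4N_1)\cap S(q^4N_2)$, then $t=t_1+t_2$ with $N_i(t_i)\le1$.

(2) Let $\tau,\gamma$ be measures with $\tau\le e^v\gamma$, where $\gamma$ is $N$-regular. If $\Gamma$ is $S(q^4N)$-separated, then $\sum_{\theta\in\Gamma}|\hat\tau(\theta)|^2\le3e^v$.
\end{lem}

\begin{proof}
Put $h_\theta=2q^2M_\theta$, and let $\rho_N$ be the measure proportional to
$$\prod_{M_\theta>0}\Big|\frac1{h_\theta}\sum_{0\le c<h_\theta}e^{2\pi ic\theta t/P}\Big|^{4q}.$$
Then $\hat\rho_N$ is nonnegative and supported on $S(q^4N)$. If $N(t)>1$, some $\|\theta t\|$ exceeds $2/h_\theta$, so $\rho_N(t)\le4^{-4q}\le P^{-4}$.

In (1), Fourier inversion gives $\rho_{N_1}*\rho_{N_2}(t)\ge1/(2P)$, which forces the decomposition. In (2), we have $\gamma\le3\gamma*\rho_N$, and the characters in $\Gamma$ are orthonormal in $L^2(\gamma*\rho_N)$. Apply Bessel's inequality to $\tau/(\gamma*\rho_N)$.
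\end{proof}

The \emph{overlap} $o_N(D,W)$ of two gauges $D,W$ over $N$ is the logarithm of the largest cardinality of an $S(N)$-separated subset of $S(q^{11}D)\cap S(q^{11}(N+W))$.

\begin{lem}\label{L3}
If $s\le q$ and $N_{i+1}\succeq q^{12}(N_i+W_i)$ for $i<s$, then $\sum_{i=1}^so_{N_i}(D,W_i)\le13\ell|D|$.
\end{lem}

\begin{proof}
Choose one element from each of the $s$ separated sets. Different choices have different sums, since otherwise the difference at the last index $i$ where they disagree would lie in $S(N_i)$. All the sums lie in $S(q^{12}D)$, which has at most $e^{13\ell|D|}$ elements.
\end{proof}

\begin{lem}\label{L4}
Let $1\le c<s\le q$, $D'=D_1+\cdots+D_c$ and $D''=D_{c+1}+\cdots+D_s$, where $N+D'+D''$ has rank at most $q^2$. Let $E:G\to[1,P^q]$ be regular for both $q^5(N+D')$ and $q^5(N+D'')$. Then there are a gauge $O$ and a $(q^{14}N+O)$-regular function $\tilde E$ with $E\le\tilde E\le e^2E$ and
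$$|O|\le5\ell\sum_{a>c}o_N(D_a,D_1+\cdots+D_{a-1}).$$
\end{lem}

\begin{proof}
Denote these overlaps by $o_a$. Let $\Theta$ be a maximal $S(q^{11}N)$-dissociated subset of $\Omega=S(q^9(N+D'))\cap S(q^9(N+D''))$. Then $|\Theta|\le2q$. Each subset sum of $\Theta$ lies in $S(2q^{10}(N+D'))$, and can be written as $\theta_0+\sum_{a>c}\theta_a$ with $\theta_0\in S(2q^{10}N)$ and $\theta_a\in S(2q^{10}D_a)$.

We split the subset sums into classes, successively for $a=s,\ldots,c+1$. Suppose that within a class the components $\theta_b$, $b>a$, differ by elements of $S(2N)$. Then the differences of the components $\theta_a$ lie in
$$S(q^{11}D_a)\cap S(q^{11}(N+D_1+\cdots+D_{a-1})).$$
So these components are covered by $e^{o_a}$ translates of $S(N)$, and we split accordingly. At the end, sums in one class differ by elements of $S(q^{11}N)$, so each class is a singleton. Hence $|\Theta|\log2\le\sum o_a$.

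Put $N'(t)=6q^{11}N(t)+6\sum_{\theta\in\Theta}\|\theta t\|$. By maximality, $N'(t)\le1$ implies $\|\theta t\|\le1/6$ on $\Omega$. Then $E(x+t)\le e^2E(x)$ by Lemma \ref{L2}(1). Take $\tilde E(x)=\max_tE(x+t)e^{-q^2N'(t)}$ and $O(t)=6q^2\sum_{\theta\in\Theta}\|\theta t\|$.
\end{proof}

\begin{lem}[\cite{SSV}; \cite{TV}, Corollary 6.20]\label{L5}
There is an absolute constant $C_0$ with the following property. A bipartite graph with parts $V_1,V_2$ and edge density at least $\alpha$ has subsets $V_i'\subseteq V_i$ with $|V_i'|\ge(\alpha/2)^{C_0}|V_i|$, such that each pair in $V_1'\times V_2'$ is joined by at least $(\alpha/2)^{C_0}|V_1||V_2|$ walks of length three.
\end{lem}

\section{Results on flattening by convolution}\label{S3}
In this section $\kappa\le u\le q$ and $d=u/\ell^2$. We write $H$ for entropy and $I$ for mutual information. For independent $\X,V$, the quantity $I(\X;\X+V)=H(\X+V)-H(V)$ does not increase when an independent summand is added to $V$.

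\begin{lem}\label{L6}
Let $N$ have rank at most $q^2$. Let $\tau,\gamma$ be measures with $\tau\le e^{u+2d}\gamma$, where $\gamma$ is $q^2N$-regular. Suppose that $|\hat\tau|\ge e^{-2d}$ on an $S(q^{20}N)$-separated set $\Gamma$ with $|\Gamma|\ge e^{u-10d}$. Then some gauge $U$ with $|U|=O(\ell u)$ satisfies $|\Gamma\cap S(q^{20}N+U)|\ge e^{u/2}$.
\end{lem}

\begin{proof}
Put $S=S(q^6N)$. By Lemma \ref{L2}(2), $|\Gamma|\le e^{u+O(d)}$, and $\{|\hat\tau|\ge e^{-5d}\}$ is covered by $e^{u+O(d)}$ translates of $S$. The usual Cauchy--Schwarz argument of Bourgain gives $\sum_{\theta,\theta'\in\Gamma}|\hat\tau(\theta-\theta')|\ge e^{-4d}|\Gamma|^2$. So the pairs with $|\hat\tau(\theta-\theta')|\ge e^{-5d}$ form a bipartite graph of density at least $e^{-5d}$.

Let $\Gamma_1,\Gamma_2$ be the sets given by Lemma \ref{L5}. By separation, a walk of length three is determined by its ends and the translates containing its three differences. These translates determine the difference of the ends up to $S(3q^6N)$. Counting triples of translates, we find that $\Gamma_1-\Gamma_2$ is covered by $e^{u+O(d)}$ translates of $S(q^7N)$.

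Let $Z_s=\sum c_\theta\theta$, where the $c_\theta$ are independent uniform integers with $|c_\theta|\le q^sM_\theta$. A shift by an element of $S(q^{s-4}N)$ changes the law of $Z_s$ by at most $q^{-2}$ in total variation. Such a change alters an entropy on $G$ by at most $2/q$.

Put $Z=Z_{11}$. Choose independent $\Gamma$-valued variables $\X,\Y$ minimizing
$$H(\X-\Y+Z)-H(Z)-(1/2+1/\ell)(H(\X)+H(\Y)).$$
The uniform variables on $\Gamma_1,\Gamma_2$ show that the minimum is at most $-2u/\ell+O(d)$. By separation it is at least $-(H(\X)+H(\Y))/\ell$. Hence $H(\X)\ge0.9u$.

Define symmetric variables by $V_0=Z_{15}$ and $V_{j+1}=V_j-V_j'+\X'-\X''$, using independent copies. Put $\iota_j=I(\X;\X+V_j)+I(\Y;\Y+V_j)$. Condition $\X$ on $\X+V_j$ and $\Y$ on $\Y+V_j'$. Minimality gives
\begin{align*}
(1/2+1/\ell)\iota_j&\ge I(\X-\Y+Z;\ \X+V_j,\ \Y+V_j')\\
&\ge H(\X-\Y+V_j-V_j')-H(V_j-V_j'-Z)\\
&\ge H(\X-\Y+V_j-V_j')-H(V_j-V_j')-2/q\ \ge\ \iota_{j+1}-2/q.
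\end{align*}
Thus $\iota_j=O(2^{-j}u+1/q)$ for $j\le2\ell$. Fix $J$ with $2^J=O(q)$ and $\iota_J\le0.01$.

The variable $V_J$ is a sum of signed copies of $\X$ and a variable $V^\circ$ with values in $S(q^{17}N)$. Add the copies to $V^\circ$ one at a time, so that for each $j$ the first $2^{j+1}-2$ of them complete a copy of $V_j$. This gives
$$H(V_J)-H(V^\circ)\le\sum_{j<J}2^{j+1}\iota_j=O(\ell u).$$

Let $\Gamma'$ be the set of $\theta\in\Gamma$ for which the relative entropy of $\theta+V_J$ with respect to $\X+V_J$ is at most $0.1$. Then $\X\in\Gamma'$ with probability at least $0.9$, so $|\Gamma'|\ge e^{u/2}$. Fix $\theta_0\in\Gamma'$ and a maximal $S(q^{20}N)$-dissociated set $\Theta\subseteq\Gamma'-\theta_0$.

For $\theta\in\Theta$, adding a uniform element of $\{0,\theta\}$ to $V_J$ raises its entropy by at most $0.1$. Adding a random subset sum of $\Theta$ therefore shows that
$$H(V^\circ)+|\Theta|\log2\le H(V_J)+0.1|\Theta|.$$
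So $|\Theta|=O(\ell u)$, and we take $U(t)=\|\theta_0t\|+\sum_{\theta\in\Theta}\|\theta t\|$.
\end{proof}

\begin{pro}\label{P1}
Let $\mu,\gamma$ be measures with $\mu\le e^u\gamma$, where $\gamma$ is $N$-regular and $N$ has rank at most $q^2$. Then $\mu\ge\sum c_\tau\tau$ for finitely many measures $\tau$ and weights $c_\tau>0$ with $\sum c_\tau\ge1-e^{-d}$, where each $\tau$ has the following properties.

(1) Its support has $N$-diameter at most $1$.

(2) There are a gauge $U_\tau$ of size $O(\ell u)$ and a $q^{23}(N+U_\tau)$-regular measure $\gamma_\tau$ such that $E_\tau=\{\mu*\tau>e^{u-d}\gamma_\tau\}$ has $\mu*\tau$-measure at most $e^{-d}$.
\end{pro}

\begin{proof}
Let $0\le\mu_0\le\mu$ have mass at least $e^{-d}$. We find a suitable $\tau$ that is at most a constant, independent of $\mu_0$, times $\mu_0$. Repeated subtraction then proves the proposition.

Put $K=K_{q^2N}$, $K_y=K(\cdot-y)$ and $K^\circ=K1_{N\le1/2}$. Some $y$ has $\mu_0*K^\circ(y)\ge e^{-d}\gamma(y)/2$. Let $\tau$ be the measure proportional to $\mu_0K^\circ(\cdot-y)$. It satisfies (1), and $\tau\le e^{u+2d}K_y$.

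{\bf Case 1.} The set $\{|\hat\tau|\ge e^{-2d}\}$ is covered by at most $e^{u-10d}$ translates of $S(q^{20}N)$. Put $K'=K_{q^{22}N}$ and $\gamma'=\mu*K'$. Let $\mu'$ be the restriction of $\mu$ to $\{\mu\le e^{u-2d}\gamma'\}$, and let $\mu''=\mu-\mu'$. Then $\gamma'\le e^{2d}\gamma$ on the support of $\mu''$.

Put $f=\mu''/\sqrt\gamma$, so that $\sum f^2\le e^u$. By Lemma \ref{L1}(2), each translate contributes to $P^{-1}\sum|\hat f|^2$ at most
$$2\sum_{x,x'}f(x)f(x')K'(x-x')\le2\sum_x\mu''(x)\gamma'(x)/\gamma(x)\le2e^{2d}.$$
By Parseval's identity,
$$\sum_z\frac{(\mu''*\tau)(z)^2}{\gamma(z-y)}\le2\sum_z(f*\tau)(z)^2\le4e^{u-4d}.$$
Take $\gamma_\tau=(\gamma'*\tau+\gamma(\cdot-y))/2$. On $E_\tau$ we have $\mu''*\tau\ge\mu*\tau/2\ge e^{u-d}\gamma(\cdot-y)/4$. Hence $\mu*\tau(E_\tau)\le32e^{-3d}$.

{\bf Case 2.} There is no such cover. Then Lemma \ref{L6} supplies $\Gamma$ and $U$. Put $K'=K_{q^{22}(N+U)}$. The Fourier transform of $\tau*K'$ has modulus at least $e^{-2d}/2$ at $e^{u/2}$ points of $\Gamma$. By Lemma \ref{L2}(2), some $y'$ has $\tau*K'(y')>e^{u/4}K_y(y')$.

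Let $\tau'$ and $\gamma'$ be the measures proportional to $\tau K'(\cdot-y')$ and $K_yK'(\cdot-y')$. By Lemma \ref{L1}(1), $\tau'\le2e^{3u/4+2d}\gamma'$. So $\tau'$ is suitable, with $\gamma_{\tau'}=\mu*\gamma'$.
\end{proof}

\begin{pro}\label{P2}
Let $\beta$ be an $N$-regular measure, where $N$ has rank at most $q$. Let $\mu$ be a measure on $X_j$ with $\mu\le\min(e^u\beta,P^{-1/2})$, and suppose that $\mu(F)\le e^{3\kappa}\beta(F)$ for all $N$-regular $F$.

Then there is a random experiment which draws $x$ from $\mu$, fails with probability at most $0.01$, and otherwise returns a label $\omega$ and a point $z\in2^m\cdot X_{j+m}$. Each label determines measures $\nu_\omega,\gamma_\omega$ and a gauge $D_\omega$ with $|D_\omega|\le\ell^9u$, such that:

(1) given $\omega$, the law of $(x,z-x)$ is at most $e^\kappa\mu\otimes\nu_\omega$;

(2) given $\omega$, the law of $z$ is at most $e^\kappa\gamma_\omega$, and $\gamma_\omega$ is $(q^{23m}N+D_\omega)$-regular;

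(3) $\nu=\sum_\omega\mathbb P(\omega)\nu_\omega$ satisfies $\nu(F)\le e^{6m\kappa}\E F(\sum_{i=0}^{m-1}2^ix_i)$ for all $2^{-m}N$-regular $F$, where the $x_i$ are independent with law $\beta$.
\end{pro}

\begin{proof}
Let $Y_i$ be the dilate $2^i\cdot X_{j+i}$. Any $k$ elements of $Y_i$ include two whose sum is in $Y_{i+1}$. Starting from $z_0=x$, we choose measures $\tau_i$ and points $z_i\in Y_i$. Put $\nu_i=\tau_1*\cdots*\tau_i$. Given $\tau_1,\ldots,\tau_i$, the law of $(x,z_i-x)$ will be at most $k^{5i}\mu\otimes\nu_i$. The conditional law $\mu_i$ of $z_i$ will be at most $e^{u_i}$ times an $N_i$-regular measure. Here $N_0=N$, $u_0=u$ and $u_{i+1}=\max(\kappa,u_i-u_i/(2\ell^2))$.

Apply Proposition \ref{P1} to $\mu_i$. Give the pair $(\tau,t)$ weight $c_\tau\tau(t)$, and call it \emph{valid} for $y$ if $y+t\in Y_{i+1}\setminus E_\tau$. Let $B$ be the set of $y$ whose valid pairs have total weight below $k^{-4}$. Suppose that $\mu_i(B)\ge1/k$. Then $k$ independent samples from $\mu_i(\cdot\,|B)$ are distinct with probability at least $1/2$. So two samples have their sum in $Y_{i+1}$ with probability at least $k^{-2}$. This gives
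$$\mu_i(B)k^{-4}\ge\mu_i(B)^2k^{-2}-2e^{-u_i/\ell^2},$$
which is false. Hence $\mu_i(B)<1/k$.

Declare failure if $z_i\in B$. Otherwise choose a valid pair $(\tau,t)$ in proportion to its weight. Declare failure also if the probability of obtaining this $\tau$, given $\tau_1,\ldots,\tau_i$, is below $c_\tau/k$. The stage fails with probability at most $2/k$. On success, put $\tau_{i+1}=\tau$, $z_{i+1}=z_i+t$ and $N_{i+1}=q^{23}(N_i+U_\tau)$. The choice multiplies densities by at most $k^4$, and conditioning on $\tau$ by at most $k$. So the asserted bounds persist.

Take $\omega=(\tau_1,\ldots,\tau_m)$, $z=z_m$ and $\nu_\omega=\nu_m$. Since $u_m=\kappa$ and $k^{5m}\le e^\kappa$, we obtain (1) and (2).

For (3), fix a point in the support of each $\tau_i$, and let $s_i$ be the sum of the first $i$ points. The conditional mean of $\tau_{i+1}$ is at most $k^4\mu_i\le k^4e^\kappa\mu*\nu_i$. Counting failures as zero, we have for $N$-regular $F$
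$$\E(F(s_{i+1})\mid\tau_1,\ldots,\tau_i)\le e^{2\kappa}\mu(F(2s_i+\cdot))\le e^{5\kappa}\beta(F(2s_i+\cdot)).$$
As a function of $s_i$, the right side is regular for twice the gauge of $F$. Iterating $m$ times, and using $\nu_m(F)\le e^mF(s_m)$, gives (3).
\end{proof}

\section{Containers for spread measures}\label{S4}
Let $\lambda\ge1$. A measure $\mu$ is \emph{$(\delta,\lambda)$-spread over $(\beta,N)$} if
\begin{equation}\label{spread}
\mu(F^{1/\lambda})\le2\big(e^{\delta|D|}\beta(F)\big)^{1/\lambda}
\end{equation}
for every gauge $D$ and every $(N+D)$-regular $F$. If this holds with $2^c$ in place of $2$, where $c\ge1$, then $\mu$ is $(\delta,c\lambda)$-spread by Jensen's inequality.

The loss $\delta|D|$ would add up if we used (\ref{spread}) repeatedly. The next result replaces it by an overlap, and overlaps have a bounded sum by Lemma \ref{L3}.

\begin{pro}\label{P3}
Let $\beta$ be an $N$-regular measure, where $N$ has rank at most $q$. Let $\mu\le e^{2w}\beta$ be $(\delta,\lambda)$-spread over $(\beta,q^{14}N)$. Let $p$ be a probability distribution on finitely many indices $i$. Suppose that $F_i:G\to[1,P]$ is $(N+D_i)$-regular, $\beta(F_i)\le2$ and $|D_i|\le qL^2$.

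Then, for $x$ in a set of $\mu$-measure at least $0.99$, there is a gauge $W$ with $|W|\le4w/\eta$ such that for all integers $v\ge1$
\begin{equation}\label{cont}
p\big\{i:\log F_i(x)\ge\ell^3(\delta\,o_N(D_i,W)+\lambda v)+\eta|D_i|\big\}\le e^{-v}.
\end{equation}
\end{pro}

\begin{proof}
Consider sequences $J$ of at most $q$ pairs $(i_a,v_a)$ with $\sum|D_{i_a}|\le q^2/2$. Put $D_J=\sum D_{i_a}$ and $v_J=\sum v_a$. For a single pair let $F_J=F_{i_1}$. Split a longer sequence into its halves $J',J''$, and define
$$K=K_{q^5(N+D_{J'})},\qquad E_J=F_{J''}*K*K,\qquad F_J=\max(1,F_{J'}F_{J''}/E_J).$$
Let $h$ be the height of the resulting binary tree, so that $h\le2\ell$ and $3^h<q^2$. By induction, $F_J$ is $3^h(N+D_J)$-regular and is at most $P^{|J|}$.

We claim that $\beta(F_J)\le2\beta(F_{J'})+1$. Put $\Phi=\beta F_{J'}$, which is regular for $N'=q^2(N+D_{J'})$. Let $\sigma_y$ be the measure proportional to $F_{J''}K(\cdot-y)$. Then $\sigma_y(e^{q^3N'(\cdot-y)})\le P^{q+1}$, so $\sigma_y(\Phi)\le2\Phi(y)$. By convexity, $1/E_J\le(1/(F_{J''}*K))*K$. Therefore
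$$\sum_x\Phi(x)F_{J''}(x)/E_J(x)\le\sum_y\sigma_y(\Phi)\le2\beta(F_{J'}),$$
as claimed. It follows that $\beta(F_J),\beta(E_J)\le q^3$.

Lemma \ref{L4} applies to $E_J$ and gives a gauge $O_J$. Call $J$ \emph{bad} for $x$ if
$$\log F_J(x)>2w+10\ell v_J\quad\text{or}\quad\log E_J(x)>\delta|O_J|+10\ell\lambda v_J,$$
the second condition being used only when $|J|>1$. By Markov's inequality and (\ref{spread}), a given $J$ is bad with $\mu$-probability at most $2q^{-6v_J}$.

Suppose that no suitable $W$ exists for $x$. Build a random sequence as follows. Given the first $a-1$ terms, let $W=\sum_{b<a}D_{i_b}$, and choose $v_a$ for which (\ref{cont}) fails. Draw $i_a$ from $p$ conditioned on the set in (\ref{cont}). Let $g_a\le\log F_{i_a}(x)$ be the threshold appearing there. Stop when $\sum g_a\ge4w$. Until then $|W|\le4w/\eta$, so the process is well defined, and it produces one of the sequences $J$ considered above.

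By construction,
$$\sum_ag_a\le\log F_J(x)+\sum_{J_1}\log E_{J_1}(x),$$
where $J_1$ runs over the internal nodes of the tree. Suppose that no node is bad. Each term lies in at most $2\ell$ internal nodes, and overlaps increase with $W$. So Lemma \ref{L4} bounds the right side by $2w+O(1/\ell)\sum g_a$, a contradiction.

Hence some block of consecutive terms is bad. A given sequence $J_1$ occurs as a block with probability at most $q\prod p_{i_a}e^{v_a}$. The $\mu$-measure of the exceptional $x$ is therefore at most
$$2q\sum_{s\ge1}\Big(\sum_{v\ge1}e^vq^{-6v}\Big)^s<0.01.\qedhere$$
\end{proof}

\section{Propagation of spread measures along a chain}\label{S5}
For $1\le b\le L^9$, a gauge has \emph{depth $b$} if its rank is at most $bL^4w$ and its size is at most $b^2L^5w$. Its size is then at most $q^{1-\varepsilon}$. If $N$ has depth $b$, $|D|\le L^4w$ and $Q\le2^L$ is a positive integer, then $Q(N+D)$ has depth $b+1$.

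A \emph{source of depth $b$ in $X_j$} is a pair $(\beta,N)$ such that $N$ has depth $b$, $\beta$ is an $N$-regular measure, and $\beta(X_j)\ge e^{-\kappa-5b}$. In particular $\beta(X_j)\ge e^{-2\kappa}$. We study the following statement.

\begin{quote}
$\cH_b(T,\delta,\lambda,u)$: for every $j$ and every source $(\beta,N)$ of depth $b$ in $X_j$, some measure $\mu\le e^u\beta$ on $X_{j+T}$ is $(\delta,\lambda)$-spread over $(\beta,N)$.
\end{quote}
Whenever it is assumed, its depth is at most $L^9$ and
\begin{equation}\label{range}
L^{-2}\le\delta\le L^{-3/2},\qquad L^2\kappa\le\lambda\le L^{5/2}\kappa,\qquad w\le u\le q/10.
\end{equation}

Let $(\beta,N)$ be a source of depth $b$, and let $N'\ge q^2N$ have depth $b+1$. By Lemma \ref{L1}(1), $\sum_a\beta(a)K_{N',a}(X_j)\ge\beta(X_j)/2$. Draw $a$ from $\beta$ conditioned on $K_{N',a}(X_j)\ge\beta(X_j)/4$, and put $\beta_a=K_{N',a}$. We call this \emph{localizing at $N'$}. Each $(\beta_a,N')$ is a source of depth $b+1$, the law of $a$ is at most $4e^{2\kappa}\beta$, and $\E\beta_a\le e^{3\kappa}\beta$.

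\begin{lem}\label{L7}
Assume $\cH_{b+1}(T,\delta,\lambda,u)$, and let $(\beta,N)$ be a source of depth $b$ in $X_j$. Then there is a measure $\mu\le e^{u+3\kappa}\beta$ on $X_{j+T}$ such that:

(1) $\mu$ is $(\delta,2\lambda)$-spread over $(\beta,N)$;

(2) $\mu(F)\le e^{3\kappa}\beta(F)$ for all $N$-regular $F$;

(3) $\mu$ is $(2,8\kappa)$-spread over $(\beta,N')$ whenever $q^2N'\le N$ and $\beta$ is $N'$-regular.
\end{lem}

\begin{proof}
Localize at $q^2N$, let $\mu_a$ be given by the hypothesis, and put $\mu=\E\mu_a$. The pointwise bound is clear, and (1) follows from Jensen's inequality. For $N$-regular $F$ we have $\mu_a(F)\le F(a)(e^uP)^{1/q^2}\le2F(a)$, which gives (2).

For (3), let $F$ be $(N'+D)$-regular and $r=|D|$. It suffices to prove $\mu(F)\le e^{2r+4\kappa}\beta(F)$, which is trivial if $r\ge q$. Otherwise put $K=K_N*K_N$. By pigeonhole $K\{D\le r\}\ge2^{-r}$, while $K\{N'>1\}\le2/P$. Hence $F\le e^{2r+2}F*K$. Now apply (2) to $F*K$, and use $\beta*K\le4\beta$.
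\end{proof}

For a gauge or function $F$ write $F^\flat(t)=F(2^{-m}t)$, the division being in $G$. This operation preserves ranks, sizes and overlaps, and $N\le2^mN^\flat$.

Assume $\cH_{b+2}(T,\delta,\lambda,u)$. The \emph{experiment} for a source $(\beta,N)$ of depth $b$ in $X_j$ has three steps. First localize at $RN^\flat$. Next apply Lemma \ref{L7} to $(\beta_a,R^3N^\flat)$, obtaining $\mu_a$. Finally apply Proposition \ref{P2} to $\beta_a$, $\mu_a$ and the gauge $2^mRN^\flat$; here $\mu_a\le P^{-1/2}$ by Lemma \ref{L1}(3).

We obtain $x,\omega,z$, with $2^{-m}z\in X_{j+T+m}$ on success. The measure $\gamma_\omega$ is regular for $N_\omega=R^2N^\flat+D_\omega$, and $|D_\omega|\le2\ell^9u$. Write $\nu_a$ for $\nu$. For every $F\ge0$ we have
\begin{equation}\label{flat}
\E_a(\beta_a*\nu_a)(F^\flat)\le e^{7m\kappa}\beta(F).
\end{equation}
Indeed, apply Proposition \ref{P2}(3) to the functions $c\mapsto\beta_a(y-c)$. This bounds the left side by $e^{6m\kappa}\E F(a+\xi)$, where $\xi=2^{-m}(t+\sum_{i<m}2^it_i)$ and $t,t_i$ are independent with law $K_{RN^\flat}$. By convexity, $\E e^{N(\xi)}\le K_{RN^\flat}(e^{2^mN^\flat})\le2$. So the law of $a+\xi$ is at most $8e^{2\kappa}\beta$.

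\begin{pro}\label{P4}
$\cH_{b+2}(T,\delta,\lambda,u)$ implies $\cH_b(T+m,\delta,4\lambda,\max(u/L,w))$.
\end{pro}

\begin{proof}
Run the experiment. Given $a$ and $\omega$, put $\Phi=\gamma_\omega/(\beta_a*\nu_\omega)$. The function $x\mapsto\sum_c\nu_\omega(c)\Phi(x+c)$ is $(R^3N^\flat+D_\omega)$-regular and has $\beta_a$-mean $1$. By Proposition \ref{P2}(1), Jensen's inequality and the spreadness of $\mu_a$,
$$\E(\Phi(z)^{1/2\lambda}\mid a,\omega)\le2e^{\kappa+\delta|D_\omega|/2\lambda}.$$
So with probability at least $0.98$ the experiment succeeds and $\Phi(z)\le e^{\delta|D_\omega|+4\lambda\kappa}$. Let $\mu$ be the law of $2^{-m}z$ conditioned on this event. By Proposition \ref{P2}(2) and (\ref{flat}), we have $\mu\le e^{u'}\beta$ with
$$u'=2\delta\ell^9u+5\lambda\kappa\le\max(u/L,w).$$

Let $F$ be $(N+D)$-regular. Then $\tilde F(x)=\sum_c\nu_a(c)F^\flat(x+c)$ is $(N+D)^\flat$-regular. Counting failures as zero, $\E(F^\flat(z)\mid a,x)\le e^\kappa\tilde F(x)$. The spreadness of $\mu_a$, (\ref{flat}) and Jensen's inequality now give $\mu(F^{1/2\lambda})\le3(e^{\delta|D|}\beta(F))^{1/2\lambda}$.
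\end{proof}

\begin{pro}\label{P5}
Assume $\cH_{b+L^7}(T,\delta,\lambda,w)$, and put $\Lambda=20\ell^3\lambda$. Let $(\beta,N)$ be a source of depth $b$ in $X_j$. Let $p$ be a distribution on finitely many indices, and let $F_i:G\to[1,P]$ be $(N+D_i)$-regular with $|D_i|\le qL^2$.

Then there are gauges $N_1\succeq N$ and $W$, and a source $(\beta^*,N^*)$ of depth $b+L^7$ in $X_{j+T+m}$, such that $N^*\succeq q^{12}(N_1+W)$ and
\begin{equation}\label{step}
\sum_ip_i\Big(\frac{\beta^*(F_i)}{\beta(F_i)}\,e^{-\ell^3\delta\,o_{N_1}(D_i,W)-2\eta|D_i|}\Big)^{1/\Lambda}\le1+\frac1L.
\end{equation}
\end{pro}

\begin{proof}
We first find $N_0\succeq N$ such that $N_1=RN_0$ satisfies
\begin{equation}\label{small}
\sum_ip_i\,o_{N_1}(D_i,W)/|D_i|\le\eta^2\qquad\text{whenever }|W|\le4w/\eta,
\end{equation}
where $0/0=0$. Start from $N_0=N$. While some $W$ violates (\ref{small}), replace $N_0$ by $q^{12}(RN_0+W)$. By Lemma \ref{L3} this happens at most $13\ell L^6$ times.

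Run the experiment for $(\beta,N_0)$. On success put $K_\omega=K_{q^2N_\omega}$, and let $y$ be $z$ plus an independent sample from $K_\omega$. Let $\beta^*$ be the image of $K_\omega(\cdot-y)$ under division by $2^m$. By Proposition \ref{P2}(2) and Lemma \ref{L1}(1), the law of $y$ given $a,\omega$ is at most $e^\kappa\gamma_\omega(y)(2\beta^*(X_{j+T+m})+1/P)$. Hence
\begin{equation}\label{dense}
\beta^*(X_{j+T+m})\ge e^{-\kappa-5}
\end{equation}
with conditional probability at least $0.98$.

For each $a$, define the $(N_0+D_i)^\flat$-regular functions
$$\tilde F_i(x)=\sum_\omega\mathbb P(\omega\mid a)\sum_c(\nu_\omega*K_\omega*K_\omega)(c)F_i^\flat(x+c),\qquad \Psi_i=\max\Big(1,\frac{\tilde F_i}{\beta_a(\tilde F_i)}\Big).$$
Counting failures as zero, $\E(\beta^*(F_i)\mid a,x)\le e^\kappa\tilde F_i(x)$. Also $\beta_a(\tilde F_i)\le4(\beta_a*\nu_a)(F_i^\flat)$. So by (\ref{flat}), with probability at least $0.99$,
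\begin{equation}\label{Z}
\sum_ip_iZ_i\le e^{8m\kappa},\qquad\text{where } Z_i=\frac{\beta^*(F_i)\,\beta_a(\tilde F_i)}{\beta(F_i)\,\tilde F_i(x)}.
\end{equation}

Apply Proposition \ref{P3} to $\mu_a$, $\beta_a$, $N_1^\flat$ and the $\Psi_i$ twice. Lemma \ref{L7} allows the parameters $(\delta,2\lambda)$ and also $(2,8\kappa)$. Fix a successful outcome for which (\ref{dense}), (\ref{Z}) and both conclusions hold. Let $W^\flat$ be the gauge from the first application, and put
$$g_i=\max\big(0,\ \log\Psi_i(x)-\ell^3\delta\,o_{N_1}(D_i,W)-2\eta|D_i|\big).$$

The first application gives $p\{g_i\ge2\ell^3\lambda v\}\le e^{-v}$, so $\sum p_ie^{4g_i/\Lambda}=O(1)$. Take $v=\lceil\ell\rceil$ in the second, and apply Markov's inequality to (\ref{small}). This shows that $g_i\le9\ell^4\kappa$ outside a set of weight $1/q+2\ell^3\eta$. By Cauchy--Schwarz,
$$\sum_ip_ie^{2g_i/\Lambda}\le e^{18\ell^4\kappa/\Lambda}+O\big(\sqrt{\ell^3\eta}\big)\le1+1/L.$$
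By (\ref{Z}) and Jensen's inequality, also $\sum p_iZ_i^{2/\Lambda}\le1+1/L$. The bracket in (\ref{step}) is at most $Z_ie^{g_i}$, so (\ref{step}) follows by Cauchy--Schwarz. Finally take $N^*=q^{12}(R^2N_0+D_\omega(2^m\,\cdot)+W)$.
\end{proof}

\begin{pro}\label{P6}
$\cH_{b+L^8}(T,\delta,\lambda,w)$ implies $\cH_b(L(T+m),\ell^5\delta,\ell^4\lambda,q/10)$.
\end{pro}

\begin{proof}
Let $(\beta,N)$, $F_i$, $p$ and $\Lambda$ be as in Proposition \ref{P5}. Put $X=X_{j+L(T+m)}$ and $\delta'=\ell^5\delta$. Apply that proposition $L$ times, each time taking the new weights proportional to the summands in (\ref{step}). By Lemma \ref{L3}, the total allowance in the exponent for $F_i$ is at most $(13\ell^4\delta+2L\eta)|D_i|\le\delta'|D_i|$.

Let $\mu$ be the last source measure conditioned on $X$. Then $\mu\le e^{q/20}/P$ by Lemma \ref{L1}(3), and
$$\sum_ip_i\,\mu(F_i^{1/\Lambda})\big(e^{\delta'|D_i|}\beta(F_i)\big)^{-1/\Lambda}\le e^{1+2\kappa/\Lambda}\le3.$$
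The measures on $X$ bounded by $e^{q/20}/P$ form a compact convex set. By the minimax theorem and compactness, one of them satisfies
\begin{equation}\label{mm}
\mu(F^{1/\Lambda})\le3\big(e^{\delta'|D|}\beta(F)\big)^{1/\Lambda}
\end{equation}
for all $(N+D)$-regular $F:G\to[1,P]$ with $|D|\le qL^2$. For larger $D$ this inequality is trivial.

Apply (\ref{mm}) to $1/(P\beta)$ truncated to $[1,P]$. It shows that the set $\{\beta\ge e^{-2\Lambda}/P\}$ has $\mu$-measure at least $1/2$. After conditioning on this set we have $\mu\le e^{q/10}\beta$. If $F$ is any $(N+D)$-regular function with $\beta(F)=1$, truncation gives
$$\mu(F^{1/\Lambda})\le7e^{\delta'|D|/\Lambda}+e^{q/10}P^{1/\Lambda-1}\le8e^{\delta'|D|/\Lambda}.$$
So $\mu$ is $(\delta',3\Lambda)$-spread, and $3\Lambda\le\ell^4\lambda$.
\end{proof}

\section{Dense sets with small sum-avoiding subsets}\label{S6}
The notation of this section is independent of that above. Let $h$ be large and $Q=\{0,\ldots,2^h-1\}^h$.

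\begin{pro}\label{P7}
There are $\exp(O(\log^2h))$ homomorphisms $\pi_s:\Z^h\to G_s$, to abelian groups of odd order at least $9^h$, with the following property. Every $B\subseteq Q$ with $|B|\ge h^{40h}$ satisfies $|\pi_s(B)|\ge0.9|G_s|$ for some $s$.
\end{pro}

\begin{proof}
Let $t\in[h^3,2h^3]$ and $t'\in[h^{10},2h^{10}]$ be powers of two. Take $t$ odd primes $p\le h^4$. For each, choose $t'$ linear forms on $\mathbb F_p^h$ such that every nonzero vector is killed by a proportion at most $(1+h^{-2})/p$ of them. Random forms work, by Chernoff's inequality. List all the resulting maps as $\chi_\sigma:\Z^h\to\mathbb F_{p_\sigma}$, where $\sigma\in\{0,1\}^l$ and $l=O(\log h)$.

If $\X$ is uniform on a subset of $Q$ of size at least $h^{13h}$, then
\begin{equation}\label{symbol}
\E_\sigma\big(\log p_\sigma-H(\chi_\sigma(\X))\big)=O(h^{-2}\log h).
\end{equation}
To see this, call a class of $\Z^h$ modulo $p$ \emph{heavy} if it has probability above $h^{-8}$. A point of $Q$ is determined by its classes modulo any $h$ of the primes. So at most $(2h^{11})^h$ points lie in $h$ or more heavy classes. On average over $p$, the heavy classes therefore have total probability $O(h^{-2})$.

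Condition on the remaining classes, of total probability $\vartheta$. The collision probability of $\chi(\X)$, averaged over the forms modulo $p$, is then at most $(1+h^{-2})/p+h^{-8}/\vartheta$. So the mean entropy deficit is at most $h^{-2}+h^{-4}/\vartheta$. Concavity of entropy gives (\ref{symbol}).

Choose $l$-element sets $S_1,\ldots,S_{2h}\subseteq\{1,\ldots,l^2\}$ with $\sum_{i'<i}2^{|S_i\cap S_{i'}|}\le6h$ for all $i$. They can be chosen successively as random transversals of $l$ blocks of size $l$, since $(1+1/l)^l<3$. For $s\in\{0,1\}^{l^2}$ put $\pi_s=(\chi_{s|S_i})_{i\le2h}$, with $G_s$ the product of the corresponding fields.

Let $\X$ be uniform on $B$. Fix $i$ and the bits of $s$ outside $S_i$. Record the first $i-1$ coordinates of $\pi_s(\X)$ for all values of $s|S_i$. This table needs at most $6h$ entries, so it takes at most $h^{24h}$ values. Except with probability $h^{-3h}$, conditioning on it leaves $\X$ uniform on at least $h^{13h}$ points. By (\ref{symbol}) and the chain rule, $\E_s(\log|G_s|-H(\pi_s(\X)))=O(h^{-1}\log h)$. The proposition follows.
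\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Take $h=\lceil\sqrt{\log_2n}\rceil$, and let $M$ be the number of maps $\pi_s$. Choose independent uniform elements $c_{i,s}\in G_s$ for $1\le i\le h$, and put
$$X_j=\{x\in Q:\text{ for each }i\le j\text{ there is }s\text{ with }\pi_s(x)=c_{i,s}\}.$$
Since $\E|X_h|\le2^{h^2}(M9^{-h})^h<1$, we may assume that $X_h=\emptyset$.

Put $k=2^hM^hh^{40h}$, and let $j<h$. Any $k$ points of $X_j$ include a set $B$ of $h^{40h}$ points which are congruent modulo $2$ and use the same $s$ for each $i\le j$. All midpoints of $B$ lie in $X_j$. By Proposition \ref{P7}, there are $s$ and $g\ne0$ with $c_{j+1,s}\pm g\in\pi_s(B)$. As $|G_s|$ is odd, the two corresponding points are distinct and their midpoint lies in $X_{j+1}$.

The affine map $\psi(x)=2^{h^2}+\sum_{i=0}^{h-1}x_i2^{hi}$ is injective on $Q$. Let $A$ consist of the $n$ largest elements of $\bigcup_{j<h}2^j\psi(X_j)$. Any $k$ elements of $A$ from one layer include two whose sum is a larger element of the union, and so lies in $A$. Hence $\phi(A)<hk=\exp(O(h\log^2h))$. Also $\max A\le2^{h^2+h}\le8^hn$.
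\end{proof}

\section{Proof of Theorem \ref{T1}}\label{S7}
We return to the notation of Section \ref{S2}, and show by induction that a chain which starts dense must be long.

\begin{BC}
$\cH_{L^9}(0,L^{-2},L^2\kappa,w)$ holds.
\end{BC}

Indeed, $\mu=\beta(\cdot\,|X_j)$ satisfies $\mu\le e^{2\kappa}\beta$, and (\ref{spread}) follows from Jensen's inequality.

\begin{ClaimA}
Let $C$ be fixed and $P$ large. If a $k$-chain in $G$ has $|X_0|\ge P/8$, then $X_T\ne\emptyset$ for some $T\ge q^{C+1}$.
\end{ClaimA}

Apply Proposition \ref{P6} once and then Proposition \ref{P4} $\lceil30/\varepsilon\rceil$ times. This round returns the last parameter to $w$ and replaces $T$ by at least $L(T+m)$. It multiplies $\delta$ and $\lambda$ by $O(\ell^5)$, and lowers the depth by at most $2L^8$. Starting from the base case, (\ref{range}) therefore remains valid for any fixed number of rounds. After $\lceil30(C+1)/\varepsilon\rceil$ rounds we have $T\ge q^{C+1}$. The uniform measure with the zero gauge is a source in $X_0$, so $X_T$ carries a measure. This proves Claim 1.

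Now let $A$ be as in Theorem \ref{T1}. Since $\varepsilon$ is arbitrary, it is enough to derive a contradiction from $\phi(A)<\exp((\log n)^{1/2-2\varepsilon})$.

Let $[2^a,2^{a+1})$ be a dyadic interval containing the most elements of $A$, and put $A_j=(2^{-a-j}\cdot A)\cap[1,2)$. Then $|A_0|\ge n/(\log n)^C$, and $A_j=\emptyset$ for some $j\le(\log n)^C$. Replace all later sets by the empty set. The sum of two elements of a dyadic interval lies in the next one. So $(A_j)$ is a $k'$-chain of reals, where $k'=\phi(A)+1$. Choose a prime $P$ with $|A_0|\le P\le2|A_0|$.

\begin{ClaimB}
There is an $8k'$-chain $(X_j)$ in $\Z/P\Z$ with $|X_0|\ge P/8$, such that $X_j$ is empty whenever $A_j$ is.
\end{ClaimB}

By averaging over a long interval, there is a real $\xi$ for which at most $4|A_0|$ pairs $(x,x')\in A_0^2$ have $\xi(x-x')$ within $1/P$ of an integer. Let $X_j$ consist of the residues of the integers $y$ with $|y-P\{\xi x\}|\le1/2$ for some $x\in A_j$. By Cauchy--Schwarz, $|X_0|\ge|A_0|/4\ge P/8$.

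Each $x$ accounts for at most two integers $y$. So any $8k'$ elements of $X_j$ include $k'$ that come from distinct points $x$ and agree in the parities of $y$ and $\lfloor\xi x\rfloor$. Two of these have $x''=(x+x')/2\in A_{j+1}$. Then $\{\xi x''\}=(\{\xi x\}+\{\xi x'\})/2$, and so $(y+y')/2\in X_{j+1}$. This proves Claim 2.

For large $n$ we have $q\sim\log n$ and $8k'\le k$. The chain of Claim 2 is thus a $k$-chain with $X_T=\emptyset$ for all $T\ge q^{C+1}$. This contradicts Claim 1, and Theorem \ref{T1} follows. \qed

\end{document}
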